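# Nearly linear time for $p$-norm flows and $p$-Laplace equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed exponent in $(1,\infty)$, we compute weighted $p$-norm minimizing flows and solve $p$-Laplace equations on arbitrary undirected graphs, to high accuracy, in $m\cdot\operatorname{polylog}$ time. Such a bound was known for the exponent 2. For other exponents the best bound was $m^{1+o(1)}$. The result covers all even edge costs with two-sided power growth, and also finite element discretizations of the $p$-Laplacian.

## 1. Introduction

Let $B$ be the edge–vertex incidence matrix of a graph with $m$ edges, and fix $r\in(1,\infty)$. The weighted $r$-norm flow problem is to minimize $\sum_e s_e|y_e|^r$ subject to $B^\top y=b$. Its dual is a graph $r'$-Laplace equation, where $r'=r/(r-1)$.

**Previous results.** For $r=2$, Spielman and Teng [ST] gave a high-accuracy algorithm running in time $m\log^{O(1)}m$. The following bounds are known for other exponents on general graphs.

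- Adil, Kyng, Peng and Sachdeva [AKPS] obtained $\tilde O(m^{1+|r-2|/(2r+|r-2|)})$.
- For unit weights and $r\ge2$, Kyng, Peng, Sachdeva and Wang [KPSW] obtained $m^{1+O(1/\sqrt r)}$ by recursive preconditioning. Adil and Sachdeva [AS] improved this to $m^{1+1/(r-1)+o(1)}$. Extending recursive preconditioning to weighted graphs is posed as an open question in [KPSW]; the obstacle is that no single tree has low stretch for two unrelated sets of weights. Partial progress is in [ABKS].
- The best bound is $m^{1+o(1)}$, from the convex-cost flow algorithm of Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva [CKL+]. That algorithm and its successors, such as [KMPS], have overhead $\exp(\log^{\Omega(1)}m)$.

Nearly linear time is known for flow diffusion with quadratic edge costs [CPW]. A recent $p$-Laplacian solver [Liv] scales nearly linearly in experiments, but its iteration count is not proved. To my knowledge, no $m\operatorname{polylog}m$ bound was known for any $r\neq2$, even for general unweighted graphs.

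**New results.** Fix an integer $q\ge3$ and put $p=q/(q-1)$. Call $g:\mathbb R\to\mathbb R$ *admissible* if it is even and $C^1$, $g(0)=0$, and on $(0,\infty)$
$$g'>0,\qquad g'(t)/t^{p-1}\text{ is nondecreasing},\qquad g'(t)/t^{q-1}\text{ is nonincreasing}.$$
The diffusion coefficient $g'(t)/t$ need not be monotone or bounded. We count operations in the real RAM model, with unit cost for powers and for evaluating $g$ and $g'$.

**Theorem 1.** Let $G$ be a connected multigraph with $m$ edges and admissible costs $g_e$. Let $0<\varepsilon<1/2$. Suppose $g_e'(1)\in[1/U,U]$, $\|b\|_\infty,\|\gamma\|_\infty\le U$ and $\sum_v b_v=0$. Let $y^*$ minimize
$$A(y)=\sum_e g_e(y_e)+\gamma\cdot y\quad\text{subject to}\quad B^\top y=b .$$
Let $x^*$ be the potential, vanishing at a fixed vertex, with $(Bx^*)_e=g_e'(y_e^*)+\gamma_e$. A randomized algorithm running in time
$$O_q\big(m\log^{O(q^2)}(mU/\varepsilon)\big)$$
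returns, with probability at least $1-\varepsilon/m$, vectors $y,x$ such that
$$B^\top y=b,\qquad A(y)\le A(y^*)+\varepsilon,\qquad \|x-x^*\|_\infty\le\varepsilon .$$

**Corollary 2.** Fix $r\in(1,\infty)$. Suppose $s_e\in[1/U,U]$ and all other data are bounded by $U$. Each of the following can be solved to accuracy $\varepsilon$ in time $m\log^{O_r(1)}(mU/\varepsilon)$.

1. Minimum-cost flow with edge costs $s_e|y_e|^r+c_ey_e^2+\gamma_ey_e$, where $c_e\ge0$. This includes $(1+\varepsilon)$-approximate weighted $r$-norm flow.
2. The graph $r$-Laplace equation with weights $s_e$, sources and Dirichlet data.
3. Minimization of $\frac1r\int|\nabla v|^r-F(v)$ over continuous piecewise linear functions with zero boundary values. Here the mesh is simplicial and shape-regular, in fixed dimension, with $m$ elements of diameters in $[1/U,U]$.

**Method.** Our outer loop resembles the damped iteration of Heid and Wihler [HW, §2.3]. A model with frozen coefficients need not majorize the energy. If it is merely comparable to the energy, then a suitably *damped* step decreases the energy, and the coefficient need not be monotone. Lemma 3 shows this for nonlinear frozen models that are solved only crudely. In this form it is also a version of iterative refinement [AKPS]. It prevents approximation losses from accumulating through a recursion.

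Two new ingredients make the recursion nearly linear.

- We build one forest for each scale of marginal cost and join the scales in a layered graph (§§4–5). This overcomes the obstacle noted in [KPSW]. It reduces the size by a factor of about $h$, with distortion $\kappa=h^{1-1/q}$.
- We give an explicit $\ell_p$–$\ell_q$ analogue of Sherman's area-convex regularizer [She] (§6). It removes the distortion using about $\kappa$ recursive calls (§7).

Since $\kappa\ll h$, a polylogarithmic $h$ suffices.

**Results used.** Besides Cheeger's inequality, we use three algorithms.

- **[EEST]** A connected multigraph with edge lengths $r_e>0$ has a spanning tree $T$ of average stretch $O(\log^3m)$, computable in nearly linear time. Hence, for weights $k_e>0$, we can find $T$ with $\sum k_ed_T(e)\le O(\log^3m)\sum k_er_e$, where $d_T(e)$ is the tree distance between the ends of $e$. For this, take $1+\lfloor mk_er_e/\sum_f k_fr_f\rfloor$ copies of each $e$.
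- **[SW]** In nearly linear time, with failure probability at most $1/m$, one can partition the vertices of a multigraph into parts that induce subgraphs of conductance $\log^{-O(1)}m$ and contain at least half the edges.
- **[GT]** Minimum-cost circulation is solvable in strongly polynomial time.

## 2. Networks and damped steps

Fix a parameter $M$, large in terms of $q$, and put $L=\lceil\log_2^3M\rceil$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $q$, as may the exponent in $\operatorname{poly}(M)$. The constants in the exponents of $L^{O(1)}$, $L^{O(q)}$ and $L^{O(q^2)}$ are absolute.

A *profile* is an even function $\varphi$, with $\varphi(0)=0$ and positive elsewhere, such that $\varphi(t)/t^p$ is nondecreasing and $\varphi(t)/t^q$ is nonincreasing for $t>0$. Sums of profiles are profiles. The *scale* of $\varphi$ is the number $\ell>0$ with $\varphi(\ell)=1$.

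A *network* is a multigraph, with loops allowed, carrying a profile $\varphi_e$ on each edge. It has *width* $W$ if all scales lie in $[1/W,W]$. Every network below has at most $M^2$ edges and width at most $2^L$; this is verified in §8. Put
$$\Phi(y)=\sum_e\varphi_e(y_e),\qquad \|y\|=\inf\{t>0:\Phi(y/t)\le1\}.$$
Then $\|y\|\le1$ if and only if $\Phi(y)\le1$, and
$$\|y\|\le\max\{1,\Phi(y)^{1/p}\}\le1+\Phi(y),\qquad \Phi\Big(\frac{y_1+\dots+y_k}{k}\Big)\le\sum_i\Phi(y_i).\tag{1}$$

Our basic problem is
$$\mathrm{OPT}=\max\{\gamma\cdot y:\ y\text{ is a circulation},\ \Phi(y)\le1\}.$$
An *$\alpha$-solution* is a feasible $y$ with $\gamma\cdot y\ge\mathrm{OPT}/\alpha$. We use three elementary facts.

**(R1) Reductions.** Let $\Pi$ be a linear map from circulations on a network $N$ to circulations on $G$, with $\|\Pi w\|\le a\|w\|$. Suppose every circulation $y$ equals $\Pi w$ for some $w$ with $\|w\|\le a'\|y\|$. Then an $\alpha$-solution on $N$ for $\Pi^\top\gamma$ gives an $aa'\alpha$-solution on $G$. We say that $G$ *reduces* to $N$ with loss $aa'$.

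**(R2) Unions.** For a disjoint union of two networks, the better of their $\alpha$-solutions is a $2\alpha$-solution.

**(R3) Guessing.** Let $\Gamma$ be the largest value of $|\gamma\cdot c|$ over the unit fundamental cycles $c$ of a spanning forest. Then $\Gamma/(mW)\le\mathrm{OPT}\le mW\Gamma$. So $O(L)$ guesses locate $\mathrm{OPT}$ within a factor 2. We run every guess and abort any run that exceeds its stated size, width or time bounds. We then normalize the outputs to $\frac12\le\|y\|\le1$ and keep the best. All outputs are exact circulations, so wrong guesses do no harm.

Call a convex $C^1$ function $A$ on an affine space $z_0+\mathcal U\subseteq\mathbb R^E$ *tame* if at each $z$ we have explicit profiles whose energy $\Phi_z$ satisfies
$$K^{-1}\Phi_z(\Delta)\le A(z+\Delta)-A(z)-\nabla A(z)\cdot\Delta\le K\Phi_z(\Delta)\qquad(\Delta\in\mathcal U),\tag{2}$$
where $1\le K=O(1)$. Sums, positive multiples and added linear terms preserve (2) with the same $K$.

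Every admissible $g$ is tame. To see this, put $\nu(t)=g'(t)/t$. The profile at $a$ is the shifted function $\nu(|a|+|t|)t^2$ of [DE]; its logarithmic derivative in $t>0$ lies in $[p,q]$. We have $g''\approx\nu(|\cdot|)$ almost everywhere, and $\theta^{q-2}\le\nu(\theta R)/\nu(R)\le\theta^{p-2}$ for $0<\theta\le1$. Since $p-2>-1$, it follows that
$$t^2\int_0^1(1-s)g''(a+st)\,ds\approx\nu(|a|+|t|)t^2 .$$

**Lemma 3 (damping).** Let $A$ be tame, with $A(z_0)-\min A\le D$ and $D\ge\varepsilon$. Suppose an oracle gives $\alpha$-approximate solutions of
$$\max\{-\nabla A(z)\cdot\Delta:\ \Delta\in\mathcal U,\ \Phi_z(\Delta)/\eta\le1\}.$$
Then $O(\alpha^q\log(2D/\varepsilon))$ calls give an $\varepsilon$-minimizer of $A$. Every call has $A(z)\le A(z_0)$ and $\eta\in[\varepsilon/2,D]$.

*Proof.* Suppose $A(z)-\min A\ge\eta$, and let $z+\Delta^*$ be the minimizer. By (2) and (1),
$$-\nabla A(z)\cdot\Delta^*\ge\eta+\Phi_z(\Delta^*)/K\ge(\eta/K)\|\Delta^*\|_{\Phi_z/\eta}.$$
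So the oracle returns $\Delta$ with $\Phi_z(\Delta)\le\eta$ and $-\nabla A(z)\cdot\Delta\ge\eta/(K\alpha)$. With the damping factor $\theta=(2K^2\alpha)^{-(q-1)}$,
$$A(z+\theta\Delta)\le A(z)-\frac{\theta\eta}{K\alpha}+K\theta^p\eta=A(z)-\frac{\theta\eta}{2K\alpha}.$$
Accept only steps that decrease $A$. Then $O(\alpha^q)$ steps reduce a gap of at most $2\eta$ to a gap of at most $\eta$. Now halve $\eta$ and repeat. ∎

## 3. Standard edges and edge reduction

A *standard edge* of length $\sigma$ and capacity $u$ has the convex profile
$$\sigma u\big(|t/u|^p+|t/u|^q\big).$$
For $|t|\le u$ this is at most $2\sigma|t|$.

For a network with $m$ edges and width $W$, define the set of *levels*
$$I=\{j_0,\dots,j_1\},\qquad j_0=\lfloor-\log_2(2mW)\rfloor,\qquad j_1=\lceil q+\log_2W\rceil .$$
Thus $|I|=O(L)$. Let $u_j(e)$ be the largest power of two $u$ with $\varphi_e(u)\le2^ju$. It lies in $2^{\pm O(L)}$ and can be found by binary search. The growth conditions give
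$$\varphi_e(u_j(e))\le2^ju_j(e)\le2^q\varphi_e(u_j(e)),\qquad u_j(e)\le u_{j+1}(e)\le2^qu_j(e).\tag{3}$$

The standard edge of length $2^j$ and capacity $u_j(e)$ is said to have *type* $(e,j)$. Its profile dominates $\varphi_e$.

Call the type *active* if $2^ju_j(e)\ge1/m$. Activity persists as $j$ increases. Active types have width $O(mW)$. If $\ell_e$ is the scale of $\varphi_e$, then $u_{j_0}(e)<\ell_e\le u_{j_1}(e)$. Hence $(e,j_0)$ is inactive and $(e,j_1)$ is active.

**Lemma 4.** Suppose $\Phi(y)\le1$. Let $\lambda(e)$ be the least $j$ such that $(e,j)$ is active and $u_j(e)\ge|y_e|$. Then
$$\sum_e2^{\lambda(e)}u_{\lambda(e)}(e)\le C_0$$
for a constant $C_0\ge1$.

*Proof.* The level $\lambda(e)$ exists because $|y_e|\le\ell_e$. At $j=\lambda(e)-1$, either the type is inactive or $u_j(e)<|y_e|$. In both cases $2^ju_j(e)\le1/m+2^q\varphi_e(y_e)$. Apply (3) and sum over $e$. ∎

**Lemma 5 (small components).** If every component has at most $k$ edges, an $O(L)$-solution can be found in time $m(kL)^{O(1)}$.

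*Proof.* Using (R3), scale $\gamma$ so that $\mathrm{OPT}\in[2C_0,4C_0]$. Replace $e$ by one parallel edge for each active type $(e,j)$, with the hard constraint $|t|\le u_j(e)$ and cost $2^j|t|$. In each component, use [GT] to maximize $\gamma\cdot y-\text{cost}$ over circulations, where $y$ is the sum of the parallel flows.

Lemma 4 shows that the optimum satisfies $\gamma\cdot y\ge1+\text{cost}$. Also $\varphi_e(t)\le2^j|t|$ for $|t|\le u_j(e)$. So (1) gives $\|y\|\le|I|(1+\text{cost})\le|I|\,\gamma\cdot y$. ∎

The next lemma follows the use of expanders in [ST, KPSW].

**Lemma 6 (edge reduction).** Take a network with $n$ vertices, $m$ edges and width $W$. In time $mL^{O(1)}$, with probability at least $1/2$, it can be reduced with loss $L^{O(1)}$ to a disjoint union of loops and a network with $nL^{O(1)}$ edges. The new width is $\operatorname{poly}(M)W$.

*Proof.* Replace each edge by parallel standard edges, one for each of its active types. By Lemma 4 and (1), this reduction has loss $O(L)$. Set the loops aside.

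There are $O(L^2)$ distinct pairs (length, capacity). For each pair, apply [SW] repeatedly to partition its edges into subgraphs of conductance $L^{-O(1)}$. Each vertex lies in $O(L^3)$ of these subgraphs in total. Pad each of the $O(L^3)$ calls with isolated edges to size at least $L^4$. Then all calls succeed with probability at least $1/2$.

Consider one such subgraph $X$, with profile $\varphi$, incidence matrix $B_X$ and degree matrix $D_X$. Replace it by a star with a new centre, together with $|E(X)|$ loops of profile $\varphi$. The star edge at $v$ has profile $\deg_X(v)\varphi(t/\deg_X(v))$. Write $\Sigma(d)$ for the energy of a flow $d$ on the star. By Jensen's inequality,
$$\Sigma(B_X^\top z)\le2\Phi_X(z).$$

Given $d$ with $\sum_vd_v=0$, put
$$x_0=D_X^{-1}d,\qquad x_{t+1}=x_t-\tfrac12D_X^{-1}B_X^\top B_Xx_t .$$
Let $Rd$ be the sum of the flows $\frac12B_Xx_t$ for $t<k$ and the flow that routes $D_Xx_k$ on a fixed spanning tree of $X$. Then $R$ is linear and $B_X^\top Rd=d$.

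By Jensen's inequality, $\sum_v\deg_X(v)\varphi(x_t(v))$ is nonincreasing in $t$. So each flow $\frac12B_Xx_t$ has energy at most $\Sigma(d)$. By Cheeger's inequality, some $k=L^{O(1)}$ ensures $\|D_Xx_k\|_1\le\|x_0\|_\infty/|E(X)|$. The tree flow then also has energy at most $\Sigma(d)$. By convexity,
$$\Phi_X\big(Rd/(k+1)\big)\le\Sigma(d).$$

Map a star flow $d$ and loop flows $z$ to $z+R(d-B_X^\top z)$. This flow has divergence $d$. Taken over all $X$, the map therefore preserves circulations, and it has norm $O(k)$. A flow $y$ on $X$ is the image of $(B_X^\top y,y)$, whose energy is at most $3\Phi_X(y)$. The map and its transpose can be applied in time $mL^{O(1)}$. Now use (R1). ∎

## 4. One forest for each level

Fix a network $G$ and a parameter $h$ with $1\le h<m\le M$. We may assume $G$ is connected, since identifying one vertex from each component does not change the circulations.

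A *rooted forest* $(F,R)$ is a spanning forest in which each tree contains exactly one vertex of $R$. A *branch* is a component of $F-R$. An edge of $G$ is *internal* if its ends lie in the same branch, and *cut* otherwise. For $v\notin R$, let $i(v)$ be its parent edge and $F^v$ its set of descendants, including $v$.

Given rooted forests $(F_j,R_j)$ for $j\in I$, put
$$\nu_j(v)=\sum_{e\ni v,\ e\text{ cut at level }j}u_j(e),\qquad\nu_{j_1+1}=0,$$
and extend $\nu_j$ additively to sets. The construction below adapts Mądry's $j$-trees [Mad]. Its additional feature is that each forest also controls the cut edges of the level above.

**Lemma 7.** In time $mL^{O(1)}$ we can construct rooted forests with $|R_j|\le mL^{O(1)}/h$ such that every branch $Q$ at level $j$ satisfies
$$\sum_{v\in Q}\deg_G(v)\le h,\qquad\sum_{v\in Q}\frac{(\nu_j+\nu_{j+1})(F_j^v)}{u_j(i(v))}\le h.\tag{4}$$

*Proof.* Let $s=O(L)$, $s\ge1$, be the weighted stretch bound from [EEST], and put $\beta=2^{-q-2}/s$. We proceed downward in $j$ and maintain
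$$\sum_{v\notin R_j}\frac{\nu_j(F_j^v)}{u_j(i(v))}\le4sm.\tag{5}$$
Start with $R_{j_1+1}$ consisting of one vertex.

*The tree.* Contract $R_{j+1}$ to a vertex $o$. Give $e$ length $r_e=1/u_j(e)$ and weight $k_e=u_j(e)$. If $e$ is the parent edge of $v$ in $F_{j+1}$, add $\beta\nu_{j+1}(F_{j+1}^v)$ to $k_e$. By (3) and (5), $\sum k_er_e\le2m$. Find a spanning tree $T$ with $\sum k_ed_T(e)\le2sm$.

Consider the following weighted pairs of vertices:

- the ends of each edge $e$, with weight $u_j(e)$;
- each pair $(v,o)$ with $v\ne o$, with weight $\beta\nu_{j+1}(v)$.

Let $\operatorname{load}(i)$ be the total weight of the pairs whose $T$-path uses $i$. The triangle inequality along the paths of $F_{j+1}$ gives
$$\sum_{i\in T}\operatorname{load}(i)r_i\le\sum_ek_ed_T(e)\le2sm.\tag{6}$$

*The roots.* Give each vertex the mass
$$\mu(v)=\deg(v)+\frac2\beta\sum_{i\in T,\ i\ni v}\operatorname{load}(i)r_i .$$
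The total mass is $mL^{O(1)}$. Root $T$ at $o$. A bottom-up greedy pass finds a set $X\ni o$ of size $mL^{O(1)}/h$ such that every component of $T-X$ has mass at most $h$. Close $X$ under lowest common ancestors, which at most doubles its size. Each component $K$ of $T-X$ is now joined to $X$ by at most two tree edges.

If there are two, delete an edge $e_K$ of least load on the path through $K$ between the two vertices of $X$. Also delete all tree edges with both ends in $X$. Undo the contraction. This gives $F_j$, with roots $R_j=R_{j+1}\cup(X\setminus\{o\})$. The number of roots grows additively over the $O(L)$ levels, so the bound on $|R_j|$ holds.

*The estimates.* Let $v\in K$. The only edges of $T$ leaving $F_j^v$ are $i(v)$ and possibly $e_K$. If $e_K$ is one of them, then $i(v)$ lies on the path from which $e_K$ was chosen, so $\operatorname{load}(e_K)\le\operatorname{load}(i(v))$. Each pair counted by $(\nu_j+\beta\nu_{j+1})(F_j^v)$ has exactly one end in $F_j^v$. Hence
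$$(\nu_j+\beta\nu_{j+1})(F_j^v)\le2\operatorname{load}(i(v)).$$
With (6), this proves (5). It also bounds both sums in (4) by $\mu(Q)\le h$. ∎

## 5. The layered network

Define a graph $\hat G$ on the vertices $(v,j)$, $j\in I$. For each edge $e=ab$ of $G$ and each level $j$, add edges as follows.

- If $e$ is internal at level $j$, join $(a,j)$ to $(b,j)$ by one *internal edge* of every active type $(e,k)$.
- If $e$ is cut at level $j$ and $(e,j)$ is active, add three *links* of type $(e,j)$. One joins $(a,j)$ to $(b,j)$. The other two are *vertical*: they join $(a,j)$ to $(a,j-1)$ and $(b,j)$ to $(b,j-1)$.

Let $N$ be the disjoint union of a coarse graph and a collection of blocks.

- The *coarse graph* $H$ consists of the links, with the vertices of each tree of $F_j$ identified in layer $j$. It has $mL^{O(1)}/h$ vertices.
- Each branch $Q$ at level $j$ has a *block*. Its vertices are $Q\times\{j\}$ and a new vertex $*$. It contains the internal edges on $Q\times\{j\}$. For each link with an end in $Q\times\{j\}$, it also contains a *stub*: a copy of that link with its other end moved to $*$.

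A link has at most one end in any given block, and at most two stubs. Each block has $O(hL)$ edges, and $N$ has $O(mL^2)$ edges.

Write $\bar s$ for the link of a stub $s$. For a flow $w$ on $N$, let $E(w)$ be its energy, and define
$$\delta_s=w_s-w_{\bar s},\qquad\kappa=h^{1/p}=h^{1-1/q},\qquad E_\kappa(w)=\sum_s\varphi_s(\kappa\delta_s).$$

**Proposition 8.** There are a constant $C_1$ and a linear map $\Pi$ from circulations on $N$ to circulations on $G$ with the following properties.

(a) $\|\Pi w\|\lesssim L^2\big(1+E(w)+E_\kappa(w)\big)$.

(b) Every circulation $y$ with $\Phi(y)\le1$ equals $\Pi w$ for a circulation $w$ with $E(w)\le C_1$ and all $\delta_s=0$.

Both $\Pi$ and $\Pi^\top$ can be applied in time $mL^{O(1)}$.

*Proof.* Place the values of $w$ on the links and internal edges of $\hat G$. By conservation in the blocks, the divergence at a non-root vertex $(v,j)$ is a signed sum of the mismatches $\delta_s$ of its stubs. By conservation in $H$, the divergences sum to zero on every tree of $F_j$. So a unique flow $f^j$ on $F_j$ cancels them. Add these flows and identify all layers, discarding the vertical links. The result is a circulation $\Pi w$ on $G$. Tree traversals compute the map and its transpose.

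**(a)** Fix a branch $Q$ at level $j$ and an exponent $k\in\{p,q\}$. For $v\in Q$, write $u_v=u_j(i(v))$, and let $c_vu_v$ be the total capacity of the stubs at vertices of $F_j^v$. The stubs at $(v,j)$ have total capacity at most $2\nu_j(v)+\nu_{j+1}(v)$. So (4) gives $\sum_{v\in Q}c_v\le2h$ and $|Q|\le h$.

The value $|f^j_{i(v)}|$ is at most the sum of $|\delta_s|$ over the stubs at $F_j^v$. Let $u_s$ be the capacity of $s$. Hölder's inequality gives
$$\sum_{v\in Q}u_v\left|\frac{f^j_{i(v)}}{u_v}\right|^k\le\Big(\sum_{v\in Q}c_v^{k-1}\Big)\sum_{s\text{ at }Q}u_s\left|\frac{\delta_s}{u_s}\right|^k .$$
For $k=q$, the first factor on the right is at most $(2h)^{q-1}\lesssim\kappa^q$. For $k=p$, it is at most $\sum_v(1+c_v)\le3h=3\kappa^p$.

These stubs have length at least $2^j$, and the profile of type $(e,j)$ dominates $\varphi_e$. Multiplying by $2^j$ and summing therefore gives
$$\sum_j\Phi(f^j)\lesssim E_\kappa(w).$$
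The rest of $\Pi w$ is a sum of $|I|^2$ flows, indexed by layer and type level, whose $\Phi$-energies total at most $E(w)$. Now apply (1).

**(b)** Take $\lambda$ from Lemma 4. Decompose $y$ into flows on simple cycles, each directed consistently with $y$. We lift each cycle to $\hat G$.

Call a map $\tau$ from the edges of the cycle to $I$ *feasible* if:

1. $\tau(e)\ge\lambda(e)$ for every $e$;
2. whenever $e,e'$ are adjacent on the cycle and $\tau(e)<l\le\tau(e')$, the edge $e$ is cut at level $l$.

The constant map $j_1$ is feasible. Choose a feasible $\tau$ with least sum. It has two further properties.

- *If $\tau(e)>\lambda(e)$, then $e$ is internal at level $\tau(e)$.* Otherwise we could lower $\tau(e)$ by one and remain feasible.
- *Every maximal arc on which $\tau\ge l$, possibly the whole cycle, contains an edge with $\lambda\ge l$.* Otherwise we could reset $\tau$ to $l-1$ on that arc and remain feasible.

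Traverse $e$ in layer $\tau(e)$, along an edge of type $(e,\lambda(e))$. Such an edge exists by the first property. Between adjacent edges with $\tau(e)<\tau(e')$, change layers along the vertical links of $e$. These exist by feasibility.

By the second property, the lifted cycle crosses between layers $l-1$ and $l$ at most $2\,\#\{e:\lambda(e)\ge l\}$ times. Its total length is therefore at most
$$\sum_e2^{\lambda(e)}+\sum_l2^{l+1}\#\{e:\lambda(e)\ge l\}\le5\sum_e2^{\lambda(e)},$$
where $e$ ranges over the cycle.

Add up the lifted cycles. An edge of $\hat G$ created for $e$ is used only by cycles through $e$, and at most once by each. If it is used, its capacity is at least $u_{\lambda(e)}(e)\ge|y_e|$. So no capacity is exceeded, and the energy is at most
$$10\sum_e2^{\lambda(e)}|y_e|\le10C_0 .$$
Give each stub the flow of its link. This defines a circulation $w$ on $N$ with $\delta=0$, $\Pi w=y$ and $E(w)\le30C_0$. ∎

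## 6. A regularizer

For a convex function $\Omega$, write
$$J_\Omega(z,z')=\Omega(z)+\Omega(z')-2\Omega\big(\tfrac{z+z'}2\big).$$

**Lemma 9.** Put $\rho=(x^2+y^{2q-2})^{1/2}$. For a large enough constant $C$, the function
$$\omega(x,y)=C\rho^p+\rho^{2-p}y^2$$
is convex and tame, and $0\le\omega\lesssim|x|^p+|y|^q$. Moreover, for all $z\in\mathbb R^2$ and $\Delta_i=(\dot x_i,\dot y_i)$,
$$|\dot x_1\dot y_2-\dot x_2\dot y_1|\lesssim J_\omega(z,z+\Delta_1)+J_\omega(z,z+\Delta_2).\tag{7}$$

*Proof.* We use $|y|\le\rho^{p-1}$ throughout. It gives the upper bound on $\omega$ at once.

Away from the origin, differentiate in a direction $\Delta=(\dot x,\dot y)$ and put $P=\dot x^2+(q-1)^2y^{2q-4}\dot y^2$. Then
$$|(\rho^2)'|\le2\rho\sqrt P,\qquad2P\le(\rho^2)''\le4P .$$
It follows that
$$p(p-1)\rho^{p-2}P\le(\rho^p)''\le2p\rho^{p-2}P$$
and
$$(\rho^{2-p}y^2)''=2\rho^{2-p}\dot y^2+O\big(\sqrt P\,|\dot y|+\rho^{p-2}P\big).$$
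For large $C$, the arithmetic–geometric mean inequality absorbs the error terms. Since $\rho^{p-2}y^{2q-4}\le\rho^{2-p}$, we obtain
$$\omega''\approx\rho^{p-2}\dot x^2+\rho^{2-p}\dot y^2.\tag{8}$$
The gradient of $\omega$ tends to zero at the origin. So $\omega$ is $C^1$ and strictly convex.

With $\rho=\rho(z)$, define the sum of two profiles
$$\Phi_z(\Delta)=(\rho+|\dot x|)^{p-2}\dot x^2+(\rho^{p-1}+|\dot y|)^{q-2}\dot y^2 .$$
We claim that
$$\omega(z+\Delta)-\omega(z)-\nabla\omega(z)\cdot\Delta\ \approx\ \Phi_z(\Delta)\ \approx\ J_\omega(z,z+\Delta).\tag{9}$$
All three expressions are continuous, and positive for $\Delta\ne0$. Each is multiplied by $t$ when the dilation $(x,y)\mapsto(t^{1/p}x,t^{1/q}y)$ is applied to both $z$ and $\Delta$.

If $\rho(\Delta)\le c\rho(z)$ for a small constant $c$, then $\rho\approx\rho(z)$ along the segment from $z$ to $z+\Delta$. Integrating (8) and using $(p-1)(q-2)=2-p$ gives (9). Otherwise, normalize so that $\rho(z)+\rho(\Delta)=1$; then (9) follows by compactness. In particular, $\omega$ is tame.

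Finally, $|\dot x\dot y|\le\Phi_z(\dot x,\dot y)$ for all $\dot x,\dot y$. This is clear if $|\dot y|\le(\rho+|\dot x|)^{p-2}|\dot x|$. Otherwise $\rho^{p-1}+|\dot y|\ge(\rho+|\dot x|)^{p-1}$, and the second term of $\Phi_z$ is at least $(\rho+|\dot x|)^{2-p}\dot y^2\ge|\dot x\dot y|$. Apply this to $(\dot x_1,\dot y_2)$ and $(\dot x_2,\dot y_1)$, and use (9), to get (7). ∎

## 7. Removing the distortion

Let $N^+$ be the graph $N$ with two extra loops for each stub.

**Proposition 10.** An $O(L^2)$-solution on $G$ can be computed with $O(\kappa\alpha^qL^2)$ calls to an $\alpha$-solver. Each call concerns the graph $N^+$, with profiles of width $\operatorname{poly}(M)W$. The additional work is $mL^{O(1)}$ per call.

*Proof.* We use dual extrapolation [Nes], analysed in the manner of [She, CST]. Using (R3), scale $\gamma$ so that $\mathrm{OPT}\in[2C_1+2,4C_1+4]$.

*Setup.* For an edge $f$ of $N$ with length $\sigma$ and capacity $u$, and for $k\in\{p,q\}$, put $w_f^{(k)}=(\sigma u)^{1/k}w_f/u$. Put $\delta_s^{(k)}=w_s^{(k)}-w_{\bar s}^{(k)}$. Then
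$$E(w)=\sum_{f,k}|w_f^{(k)}|^k,\qquad E_\kappa(w)=\sum_{s,k}|\kappa\delta_s^{(k)}|^k .$$
Write a circulation on $N^+$ as $z=(w,\xi,\zeta)$, where $\xi_s,\zeta_s$ are the loop flows. Define
$$
\begin{aligned}
E^+(z)&=E(w)+\sum_s\big(|\xi_s|^q+|\zeta_s|^p\big),\\
\Psi(z)&=E^+(z)-\gamma\cdot\Pi w,\\
\Omega(z)&=\sum_s\sum_{f\in\{s,\bar s\}}\big[\omega(w_f^{(p)},\xi_s)+\omega(\zeta_s,w_f^{(q)})\big],\\
S(z,\tilde z)&=\kappa\sum_s\big(\xi_s\tilde\delta_s^{(p)}+\zeta_s\tilde\delta_s^{(q)}-\tilde\xi_s\delta_s^{(p)}-\tilde\zeta_s\delta_s^{(q)}\big).
\end{aligned}
$$
The form $S$ is bilinear and skew. By Lemma 9, $0\le\Omega\le C_2E^+$ for a constant $C_2$, and for some $\Lambda=O(\kappa)$,
$$|S(z'-z,z''-z)|\le\Lambda\big(J_\Omega(z,z')+J_\Omega(z,z'')\big).\tag{10}$$

*Iteration.* Put $T=\lceil C_2\Lambda\rceil$, $a_1=0$, and
$$A_t=\Lambda\Omega+t\Psi+\sum_{i=1}^tS(z_i,\cdot).$$
For $t=1,\dots,T$, let $z_t$ be a $\frac14$-minimizer of $A_{t-1}+\Psi+S(a_t,\cdot)$. Then let $a_{t+1}$ be a $\frac14$-minimizer of $A_t$. All minimizations are over circulations on $N^+$. Note that $a_1$ minimizes $A_0$.

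*Convergence.* Suppose $A-\Lambda\Omega$ is convex and $a$ is a $\frac14$-minimizer of $A$. Comparing with the midpoint of $a$ and $z$ gives
$$A(z)\ge A(a)+\Lambda J_\Omega(a,z)-\tfrac12 .$$
Apply this first to $z_t$ and then to $a_t$. Using skewness and (10), we get for every $z$
$$
\begin{aligned}
A_t(z)&\ge A_{t-1}(z_t)+\Psi(z_t)+S(z_t-a_t,z-z_t)+\Lambda J_\Omega(z_t,z)-\tfrac12\\
&\ge A_{t-1}(a_t)+\Psi(z_t)-1 .
\end{aligned}
$$
By induction,
$$\sum_{i\le t}\Psi(z_i)\le t+A_t(z)\qquad\text{for all }z.\tag{11}$$

Let $\bar z=(\bar w,\bar\xi,\bar\zeta)$ be the average of $z_1,\dots,z_T$. By convexity and the choice of $T$,
$$\Psi(\bar z)\le1+2E^+(z)-\gamma\cdot\Pi w+S(\bar z,z).$$
Take $w$ to be the lift of an optimal circulation given by Proposition 8(b), so that its mismatches vanish. Minimize the right side over $\xi$ and $\zeta$. For a constant $c>0$, this gives
$$E(\bar w)-\gamma\cdot\Pi\bar w\le1+2C_1-\mathrm{OPT}-cE_\kappa(\bar w).$$
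By Proposition 8(a),
$$\gamma\cdot\Pi\bar w\ge1+E(\bar w)+cE_\kappa(\bar w)\gtrsim L^{-2}\|\Pi\bar w\|.$$
Since $\mathrm{OPT}=O(1)$, normalizing $\Pi\bar w$ gives an $O(L^2)$-solution.

*Subproblems.* Each of the $2T$ objectives is a linear function plus $\Lambda\Omega+tE^+$, with $1\le t\le T$. It is therefore tame. We minimize it by Lemma 3, starting at $0$. It remains to bound the initial gaps and the widths.

By Proposition 8(a), $|\gamma\cdot\Pi w|\le\operatorname{poly}(M)$ whenever $E(w)\le1$. So (1) and Young's inequality give $\Psi\ge E^+/2-\operatorname{poly}(M)$. Taking $z=0$ in (11) yields $E^+(z_i)\le\operatorname{poly}(M)$, uniformly in $i$. Also $|S(z,\tilde z)|\lesssim\kappa$ whenever $E^+(z),E^+(\tilde z)\le1$.

Hence $A_t\ge E^+/4-\operatorname{poly}(M)$ for $t\ge1$, and so $E^+(a_{t+1})\le\operatorname{poly}(M)$. The same kind of lower bound then holds for the objective that defines each $z_t$. Every objective vanishes at $0$. So every initial gap is at most $\operatorname{poly}(M)$, and every point $z$ queried in Lemma 3 has $E^+(z)\le\operatorname{poly}(M)$.

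Put $A^\circ=\Lambda\Omega+tE^+$, so that $E^+\le A^\circ\le\operatorname{poly}(M)E^+$. By (2), the frozen profile of an edge $f$, evaluated at $\theta$, is comparable to
$$A^\circ(z+\theta\mathbf 1_f)+A^\circ(z-\theta\mathbf 1_f)-2A^\circ(z).$$
Let $\ell_f$ be the scale of $f$ in $E^+$. This expression is at most $\operatorname{poly}(M)$ at $\theta=\ell_f$, and at least $1$ at some $\theta=\operatorname{poly}(M)\ell_f$. The frozen profiles therefore have width $\operatorname{poly}(M)W$. Dividing by $\eta\in[1/8,\operatorname{poly}(M)]$ preserves this bound.

There are $O(L)$ guesses, $O(\kappa)$ subproblems per guess, and $O(\alpha^qL)$ calls per subproblem. ∎

## 8. The recursion

**Theorem 11.** On a network with $m\le M$ edges and width $\operatorname{poly}(M)$, an $L^3$-solution can be found in time $mL^{O(q^2)}$. The failure probability is at most $\operatorname{poly}(M)2^{-L}$.

*Proof.* Put $h=L^{Cq^2}$ for a large absolute constant $C$. If $m\le h$, use Lemma 5. Otherwise use Proposition 10. For large $M$, either method gives an $L^3$-solution.

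Answer each call on $N^+$ as follows.

1. Solve the union of the blocks and loops by Lemma 5.
2. Apply Lemma 6 to $H$. Solve the resulting loops by Lemma 5. Solve the remaining network, which has $mL^{O(1)}/h$ edges, recursively.
3. Repeat step 2 independently $L$ times, and keep the best normalized answer from steps 1 and 2.

By (R1) and (R2), this is an $\alpha$-solver with $\alpha=L^{O(1)}$, provided one of the $L$ applications of Lemma 6 succeeds. The value of $\alpha$ depends neither on $h$ nor on the depth of the recursion.

The total number of edges in all immediate recursive calls is at most
$$\kappa L^{O(q)}\cdot\frac{mL^{O(1)}}h=mL^{O(q)}h^{-1/q}\le\frac m2 ,$$
by the choice of $C$. The work outside these calls is $mh^{O(1)}L^{O(q)}=mL^{O(q^2)}$. Summing the geometric series gives the running time.

The depth is at most $\log_2M$, and each step multiplies the width by $\operatorname{poly}(M)$. All widths are thus $2^{O(\log^2M)}\le2^L$. All intermediate networks have $ML^{O(1)}\le M^2$ edges. This verifies the assumptions of §2.

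There are $\operatorname{poly}(M)$ calls in total. In each, all $L$ applications of Lemma 6 fail with probability at most $2^{-L}$. A union bound finishes the proof. ∎

**Proof of Theorem 1.** Take $M=\max\{mU/\varepsilon,M_0\}$, where $M_0$ is large in terms of $q$. Start from the flow that routes $b$ on a spanning tree. The function $A$ is tame. By the growth conditions, the initial gap is at most $\operatorname{poly}(M)$. On the initial sublevel set we have $\|y\|_\infty\le\operatorname{poly}(M)$, so the frozen profiles there have width $\operatorname{poly}(M)$.

Apply Lemma 3, with Theorem 11 as the oracle, to accuracy $\varepsilon'=M^{-C(q)}$. This gives $y$ within the stated time and failure probability.

By (2) at $y^*$, we have $\|y-y^*\|_\infty\le\operatorname{poly}(M)(\varepsilon')^{1/q}$. On the relevant interval, each $g_e'$ is Hölder continuous with exponent $p-1$ and constant $\operatorname{poly}(M)$. Neither polynomial depends on $C(q)$. Define $x$ by summing $g_e'(y_e)+\gamma_e$ along a spanning tree. For $C(q)$ large enough, $\|x-x^*\|_\infty\le\varepsilon$. ∎

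**Proof of Corollary 2.** Choose an integer $q\ge\max\{3,r,r'\}$.

(1) The functions $s_e|t|^r+c_et^2$ are admissible. For pure $r$-norm flow, scale so that $\|b\|_\infty=1$. The optimum is then at least $1/(Um^r)$, so additive accuracy gives relative accuracy.

(2) Let $g_e'$ be the inverse of $t\mapsto s_e|t|^{r-2}t$. Then $x^*$ minimizes
$$\frac1r\sum_es_e|(Bx)_e-\gamma_e|^r-b\cdot x .$$
To impose Dirichlet data, merge the boundary vertices into the vertex where $x$ vanishes, and move their prescribed values into $\gamma$.

(3) Merge the boundary nodes. Form a graph with one edge for each pair consisting of an element $T$ and an edge of $T$. Let $h_T$ be the diameter of $T$. By shape regularity, a piecewise linear function $\Delta$ satisfies $|\nabla\Delta|_T\approx\max_{e\subset T}|(B\Delta)_e|/h_T$.

The first-order Taylor remainder of $|\cdot|^r$ at a vector $a$, with increment $d$, is comparable to $(|a|+|d|)^{r-2}|d|^2$ [DE]. So the finite element energy is tame on $\mathcal U=\operatorname{im}B$, with constants depending also on dimension and shape regularity. At $v$ we may take the profiles $f_e$ given by
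$$f_e'(t)=|T|\,h_T^{-2}\max\{|\nabla v|_T,\ |t|/h_T\}^{r-2}\,t .$$
Their convex conjugates are explicit and admissible.

Lemma 3 requires us to approximately maximize a linear function $c\cdot\Delta$ subject to $\sum_ef_e((B\Delta)_e)/\eta\le1$. Using logarithmically many guesses, scale $c$ so that the maximum lies in $[3,6]$. All data are polynomially bounded. Theorem 1, applied to the conjugates of $f_e/\eta$, then gives a potential $\Delta$ with
$$c\cdot\Delta\ge1+\sum_ef_e((B\Delta)_e)/\eta .$$
By (1), normalizing $\Delta$ gives a constant-factor approximation. Lemma 3 completes the proof. ∎

**Scope.** The exponent of the logarithm is large, and I have not optimized it or analysed finite-precision arithmetic. It grows as $r\to1$ or $r\to\infty$, so the theorem does not give nearly linear time for exact maximum flow.
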